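# Uniform gradient bounds fail in the periodic homogenization of the p-Laplace system

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $b$ be a positive, smooth, periodic function on $\mathbb R^n$, and let $u_\epsilon=(u_\epsilon^1,\dots,u_\epsilon^N)$ be a weak solution to
$$\nabla\cdot\big(b(x/\epsilon)\,|\nabla u_\epsilon|^{p-2}\nabla u_\epsilon\big)=0 .$$
Interior gradient bounds independent of $\epsilon$ hold when $p=2$, by a theorem of Avellaneda and Lin, and when $b$ is constant, by a theorem of Uhlenbeck. We show that they are false in general. For $n\ge6$, $N\ge12$ and $p\ge96$ there is a trigonometric polynomial $b$ for which solutions of bounded energy converge to a map that is homogeneous of degree less than one. Uniform $L^q$ gradient estimates for large $q$ fail as well.

## 1. Introduction

We write $B_r$ for the open ball in $\mathbb R^n$ with center $0$ and radius $r$, and $S$ for the unit sphere. If $P,Q$ are $N\times n$ matrices, then $P:Q=\sum P_{li}Q_{li}$ and $|P|^2=P:P$. Periodic always means $\mathbb Z^n$ periodic. Fix $1<p<\infty$, $\epsilon>0$, and a positive continuous periodic function $b$. A map $u_\epsilon\in W^{1,p}(B_1;\mathbb R^N)$ is a weak solution of the $p$-Laplace system with coefficient $b(x/\epsilon)$ if
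$$\int_{B_1} b(x/\epsilon)\,|\nabla u_\epsilon|^{p-2}\,\nabla u_\epsilon:\nabla\zeta\,dx=0\qquad\text{for all }\zeta\in W^{1,p}_0(B_1;\mathbb R^N).\tag{1.1}$$
For smooth $b$, such a map has a locally Hölder continuous gradient [U], [T], but the resulting estimates depend on $\epsilon$. We are concerned with whether
$$r^{-n}\int_{B_r}|\nabla u_\epsilon|^p\,dx\le C\int_{B_1}|\nabla u_\epsilon|^p\,dx,\qquad \epsilon\le r\le 1,\tag{1.2}$$
holds with $C$ independent of $\epsilon$ and $r$. This is the large scale Lipschitz estimate, and a uniform interior gradient bound would imply it. We prove that it can fail.

**Theorem 1.1.** *Let $n\ge6$ be even, $N=n(n+2)/4$, and $p\ge 4n(n-2)/(n-5)$. There exist a positive periodic trigonometric polynomial $b$, a number $\gamma\in(0,1)$, and solutions $u_\epsilon$ of (1.1) which are bounded in $W^{1,p}(B_1;\mathbb R^N)$ and converge uniformly, as $\epsilon\to0$, to a nonzero map homogeneous of degree $\gamma$. In particular, for some $c>0$ and every $0<r<1$,*
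$$\liminf_{\epsilon\to0}\ r^{-n}\int_{B_r}|\nabla u_\epsilon|^p\,dx\ge c\,r^{-p(1-\gamma)},\qquad 
\lim_{\epsilon\to0}\|\nabla u_\epsilon\|_{L^q(B_r)}=\infty\ \text{ if }\ \frac n{1-\gamma}\le q\le\infty .\tag{1.3}$$
*If $0<\beta<n-5$ and $p$ is large enough, depending on $n$ and $\beta$, one can take $\gamma<1-\beta/p$.*

Adding dummy variables and zero components, we see that (1.2) fails whenever $n\ge6$, $N\ge12$, $p\ge96$, and whenever $n\ge8$, $N\ge20$, $p\ge64$. Uniform $C^{0,\alpha}$ bounds fail for $\alpha>\gamma$. By the last assertion of the theorem, for each $\theta>1$ there are $n,N,p$ for which no uniform $L^{\theta p}$ gradient bound holds. Our argument says nothing about $n\le5$ or about $p$ near $2$.

Avellaneda and Lin [AL] proved uniform gradient bounds for linear periodic systems, which include (1.1) with $p=2$. For scalar, uniformly convex functionals of quadratic growth, large scale Lipschitz estimates hold even in random media, by Armstrong and Smart [AS]. The closest earlier work that we know of is by Koch and Schäffner [KS]. They obtain uniform large scale $L^q$ gradient estimates for scalar equations of $p$-Laplace type, and large scale Lipschitz estimates in the nondegenerate case. Quantitative homogenization of uniformly elliptic nonlinear systems, including systems of Uhlenbeck type, is studied in [FN].

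For general convex integrands and $N>1$, gradient bounds fail even without oscillating coefficients, by the examples of Šverák and Yan [SY]. Those examples do not decide (1.2), because their integrands are designed to fit a given singular map, whereas the integrand in (1.1) is a function of $|\nabla u|$ at every point. We need a singular map whose integrand can be produced from $b(x)|\nabla u|^p$ by homogenization.

As in [N] and [SY], we look for an equivariant homogeneous map. We identify $\mathbb R^n$ with $\mathbb C^{n/2}$ and show that $|z|^{\gamma-2}z\otimes z$, for some $\gamma<1$, minimizes a combination of the $p$-energy and the average of the $p$-energies along complex lines. This integrand is approximated by reinforcing a uniform medium with thin sheets, a device familiar from the theory of reticulated structures [CS]. A periodic medium has only finitely many linear symmetries, so we must also show that the singular solution survives the approximation. For this we prove that it is nondegenerate, and then use a Galerkin degree argument of the type found in [S].

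## 2. Proof of Theorem 1.1

Throughout, $n=2m$, $N$ and $p$ are as in the theorem, so that $p>n$. The letters $c,C$ stand for positive constants whose values may change. For a positive continuous periodic $b$ put
$$H_b(P)=\min_{v}\int_{\mathbb T^n} b\,|P+\nabla v|^p\,dx,\qquad \mathbb T^n=\mathbb R^n/\mathbb Z^n,\tag{2.1}$$
where $v$ ranges over $W^{1,p}(\mathbb T^n;\mathbb R^N)$. This function is homogeneous of degree $p$, and it is strictly convex by the inequalities of Clarkson and Jensen. Freezing the minimizer $v$ gives a differentiable function touching $H_b$ from above at $P$. Hence the convex function $H_b$ is $C^1$.

We use the homogenization theorem for convex integrals ([M], [BD, Chapter 14]) in the following form. If $u\in W^{1,p}(B_1;\mathbb R^N)$, then the solutions of (1.1) in $u+W_0^{1,p}$ converge weakly in $W^{1,p}$ to the minimizer of $\int_{B_1}H_b(\nabla v)\,dx$ in that class. Our task is therefore to choose $b$ so that this functional has a nonzero minimizer homogeneous of degree $\gamma<1$.

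We first write down the equation for homogeneous solutions. Let $\nabla_S$ and $\Delta$ be the gradient and Laplacian on $S$. For $\phi\in W^{1,p}(S;\mathbb R^N)$ and $\omega\in S$ set
$$P(\phi,\gamma)=\nabla_S\phi+\gamma\,\phi\otimes\omega,\qquad \kappa=\kappa(\gamma)=n-1+(p-1)(\gamma-1).$$
If $H$ is convex, $C^1$, and homogeneous of degree $p$, define
$$\langle \mathcal A_H(\phi,\gamma),\xi\rangle=\int_S DH\big(P(\phi,\gamma)\big):(\nabla_S\xi-\kappa\,\xi\otimes\omega).\tag{2.2}$$
Suppose that $\mathcal A_H(\phi,\gamma)=0$ with $\gamma,\kappa>0$, and let $u(r\omega)=r^\gamma\phi(\omega)$. Then $\nabla u=r^{\gamma-1}P(\phi,\gamma)$ belongs to $L^p(B_1)$, because $n+p(\gamma-1)=\kappa+\gamma>0$. Testing with products $f(r)\xi(\omega)$ and integrating by parts in $r$ shows that $\nabla\cdot DH(\nabla u)=0$ away from $0$. Cutting off a test function in $B_\rho$ produces an error $O(\rho^\kappa)$, so the equation also holds across $0$. By convexity,
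$$u=r^\gamma\phi\ \text{ minimizes }\int_{B_1}H(\nabla v)\,dx\text{ among maps with its boundary values.}\tag{2.3}$$

**A singular solution.** Identify $\mathbb R^n$ with $\mathbb C^m$, and identify $\mathbb R^N$ with the complex symmetric $m\times m$ matrices under the Hilbert–Schmidt norm. Let
$$Y(z)=(z_jz_k)_{j,k=1}^m,\qquad z\in S .$$
Then $|Y|=1$ and $\Delta Y=-2nY$. If $T$ is differentiation along the unit Killing field $z\mapsto iz$, then $TY=2iY$. For a complex line $L\subset\mathbb C^m$ through $0$, let $\pi_L$ be the orthogonal projection onto $L$. Let $dL$ be the unitarily invariant probability measure on these lines, and put
$$F_0(P)=\int |P\pi_L|^p\,dL,\qquad F_1(P)=|P|^p .$$

Fix $z\in S$ and let $P=P(Y,\gamma)$. Then $Pz=\gamma Y$ and $P(iz)=2iY$, while $Pv=(v_jz_k+z_jv_k)$ for $v\perp\mathbb Cz$. So $P^TP$ equals $\gamma^2$ on $\mathbb Rz$, $4$ on $\mathbb R\,iz$, and $2$ on $(\mathbb Cz)^\perp$. With $\sigma=\sigma(L)=1-|\pi_Lz|^2$, this gives
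$$|P|^2=\gamma^2+2n,\qquad |P\pi_L|^2=(\gamma^2+4)(1-\sigma)+4\sigma=4+\gamma^2(1-\sigma).\tag{2.4}$$
Let $w=(4+\gamma^2(1-\sigma))^{p/2-1}$, so that $DF_0(P)=pP\int w\,\pi_L\,dL$. The weight $w$ is invariant under the unitary maps preserving $\mathbb Cz$. Hence $\int w\,\pi_L\,dL$ equals $a_1$ on $\mathbb Cz$ and $a_2$ on $(\mathbb Cz)^\perp$, where
$$a_1=\int w\,(1-\sigma)\,dL,\qquad a_2=\frac1{m-1}\int w\,\sigma\,dL .$$
These numbers do not depend on $z$. Consequently
$$\langle\mathcal A_{F_0}(Y,\gamma),\xi\rangle=p\int_S\big[a_2\nabla_SY:\nabla_S\xi+(a_1-a_2)\,TY\cdot T\xi-\gamma\kappa\,a_1\,Y\cdot\xi\big].$$
Integrating by parts, and arguing in the same way for $F_1$, we get
$$\mathcal A_{F_0}(Y,\gamma)=-p\,\Phi_0(\gamma)\,Y,\qquad \mathcal A_{F_1}(Y,\gamma)=p\,\Phi_1(\gamma)\,Y,\tag{2.5}$$
where
$$\Phi_0(\gamma)=\int w\,\big[\gamma\kappa(1-\sigma)-4\big]\,dL,\qquad \Phi_1(\gamma)=(\gamma^2+2n)^{p/2-1}(2n-\gamma\kappa).$$

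We now determine the signs of $\Phi_0$ and $\Phi_1$. Under $dL$, the variable $\sigma$ has density $(m-1)\sigma^{m-2}$ on $(0,1)$. Under $w\,dL$, its density is therefore proportional to $\sigma^{m-2}(1-\vartheta\sigma)^{p/2-1}$, where $\vartheta=\gamma^2/(4+\gamma^2)<1$. Extending this density to $(0,1/\vartheta)$ strictly increases the mean, and makes $\vartheta\sigma$ a beta variable with parameters $m-1$ and $p/2$. Thus
$$\frac{\int w\sigma\,dL}{\int w\,dL}<\frac{m-1}{\vartheta\,(m-1+p/2)} .$$
It follows that $\Phi_0(\gamma)>0$ whenever $\gamma,\kappa>0$ and
$$\frac4{\gamma\kappa}+\Big(1+\frac4{\gamma^2}\Big)\frac{n-2}{n-2+p}\le1 .\tag{2.6}$$
The left side decreases as $\gamma$ increases. At $\gamma=1$, inequality (2.6) is exactly the hypothesis $p\ge4n(n-2)/(n-5)$. If $0<\beta<n-5$, it also holds at $\gamma=1-\beta/p$ for large $p$, since then $\gamma\kappa\to n-1-\beta>4$. Let $\gamma_*$ be $1$ or $1-\beta/p$, according to which assertion of the theorem is being proved.

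The product $\gamma\kappa$ is increasing where $\gamma,\kappa>0$. It equals $n-1$ at $\gamma=1$ and exceeds $2n$ at $\gamma=2$, so it equals $2n$ at a unique $\gamma_1\in(1,2)$. By continuity there is $\gamma_-<\gamma_*$ such that $\gamma$, $\kappa$ and $\Phi_0$ are positive on $[\gamma_-,\gamma_1]$. Also $\Phi_1>0$ on $[\gamma_-,\gamma_1)$ and $\Phi_1(\gamma_1)=0$. By (2.5), for $\gamma$ in this interval the convex integrand
$$F^\gamma=\Phi_1(\gamma)F_0+\Phi_0(\gamma)F_1\qquad\text{satisfies}\qquad \mathcal A_{F^\gamma}(Y,\gamma)=0 .\tag{2.7}$$

**Nondegeneracy.** Let $G\subset O(n)$ be the finite group generated by the permutations of $z_1,\dots,z_m$, the multiplication of one coordinate by $i$, and the map $z\mapsto\bar z$. It preserves $\mathbb Z^n$, permutes the complex lines, and acts irreducibly on $\mathbb R^n$. For each $g\in G$ there is a unique $R_g\in O(N)$ with $Y\circ g=R_gY$. We call $\phi$ equivariant if $\phi\circ g=R_g\phi$ for all $g\in G$.

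We call an integrand $H$ admissible if it is convex, $C^1$, homogeneous of degree $p$, and satisfies $H(RPg)=H(P)$ for all $R\in O(N)$ and $g\in G$. The integrands $F^\gamma$ are admissible, and so is $H_b$ when $b$ is $G$ invariant. If $H$ is admissible and $\phi$ is equivariant, then (2.2) is unchanged when $\xi$ is replaced by $R_g^{-1}\,\xi\circ g$. By averaging over $G$, it is enough to test (2.2), or its linearization, with equivariant $\xi$.

Let $X$ be the space of equivariant maps in $W^{1,2}(S;\mathbb R^N)$, and let $X_0=\{\psi\in X:\int_S\psi\cdot Y=0\}$. Hold $F=F^\gamma$ fixed and linearize $(\psi,s)\mapsto\mathcal A_F(Y+\psi,\gamma+s)$ at $(0,0)$. With $P_0=P(Y,\gamma)$, the result is the operator $\mathcal L_\gamma:X_0\times\mathbb R\to X^*$ given by
$$\begin{aligned}\langle\mathcal L_\gamma(\psi,s),\xi\rangle={}&\int_S D^2F(P_0)\big[\nabla_S\psi+(\gamma\psi+sY)\otimes\omega\big]:(\nabla_S\xi-\kappa\,\xi\otimes\omega)\\&-(p-1)\,s\int_S DF(P_0):\xi\otimes\omega .\end{aligned}\tag{2.8}$$
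For $\gamma$ in a neighborhood of $[\gamma_-,\gamma_1]$, the form $D^2F(P_0)$ is positive definite. So $\mathcal L_\gamma$ is Fredholm of index zero. By (2.4) it depends real analytically on $\gamma$. We show next that
$$\mathcal L_{\gamma_1}\text{ is invertible.}\tag{2.9}$$

At $\gamma=\gamma_1$ the integrand is a positive multiple of $|P|^p$. The equation being linearized is then
$$\operatorname{div}_S(h^{p-2}\nabla_S\phi)+\gamma\kappa\,h^{p-2}\phi=0,\qquad h^2=\gamma^2|\phi|^2+|\nabla_S\phi|^2 .$$
Let $(\psi,s)$ be in the kernel, so that $\psi$ is smooth by elliptic regularity. Put $\chi=\psi\cdot Y$, and let $\eta$ be the variation of $\log h$. Since $h$ is constant when $\phi=Y$, we have
$$\Delta\psi+2n\psi+(p-2)\,\nabla_S\eta\cdot\nabla_SY+(\gamma\kappa)'\,s\,Y=0,\tag{2.10}$$
$$(\gamma^2+2n)\,\eta=\gamma^2\chi+\nabla_S\psi:\nabla_SY+\gamma s .\tag{2.11}$$
Take the inner product of (2.10) with $Y$. The third term drops out because $|Y|=1$. Integrating over $S$ and using $(\gamma\kappa)'>0$, we find $s=0$. Hence $Y\cdot\Delta\psi=-2n\chi$ at every point. Computing $\Delta(\psi\cdot Y)$ and using (2.11), we obtain
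$$\nabla_S\psi:\nabla_SY=\tfrac12\Delta\chi+2n\chi,\qquad \eta=\chi+\frac{\Delta\chi}{2(\gamma^2+2n)} .\tag{2.12}$$
In particular, the vector field $\sum_l\psi^l\nabla_SY^l$ has divergence $\frac12\Delta\chi$.

Now multiply (2.10) by $\psi$ and integrate by parts. Let $\chi_j$ be the component of $\chi$ in the spherical harmonics of degree $j$, and let $\lambda_j=j(j+n-2)$. Then
$$\int_S\big(|\nabla_S\psi|^2-2n|\psi|^2\big)=-\frac{p-2}2\int_S\eta\,\Delta\chi=\frac{p-2}{2(\gamma^2+2n)}\sum_j\lambda_j\Big(\gamma^2+2n-\frac{\lambda_j}2\Big)\int_S\chi_j^2 .\tag{2.13}$$
Equivariance gives $\psi(iz)=-\psi(z)$. So $\psi$ is even and has mean zero, and the left side of (2.13) is nonnegative.

On the other hand, $\chi$ is $G$ invariant. Thus $\chi_j=0$ for odd $j$, and $\chi_2=0$ because $G$ acts irreducibly. For $j\ge4$,
$$\gamma^2+2n-\lambda_j/2\le\gamma_1^2-4<0 .$$
So the right side of (2.13) is nonpositive, and both sides vanish. We conclude that the components of $\psi$ are spherical harmonics of degree two and that $\chi$ is constant. The constant is $0$, since $\psi\in X_0$.

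A real quadratic form which changes sign under $z\mapsto iz$ is the real part of a holomorphic one. Hence $\psi=MY$ for a real linear map $M$, and $M$ commutes with every $R_g$. Under conjugation and the diagonal elements of $G$, the space $\mathbb R^N$ splits into pairwise inequivalent, absolutely irreducible pieces. These are the real part of each diagonal entry, the imaginary part of each diagonal entry, and each off diagonal entry. So $M$ is a scalar on each piece, and the permutations leave only three distinct scalars. Therefore
$$0=\chi=\mu_1\sum_j(\operatorname{Re}z_j^2)^2+\mu_2\sum_j(\operatorname{Im}z_j^2)^2+\mu_3\sum_{j\ne k}|z_jz_k|^2 .$$
Evaluating at $e_1$, $e^{i\pi/4}e_1$ and $(e_1+e_2)/\sqrt2$ gives $\mu_1=\mu_2=\mu_3=0$. Thus $\psi=0$, which proves (2.9).

By the analytic Fredholm theorem, a real analytic family of Fredholm operators on an interval which is invertible at one point is invertible off a discrete set. We may therefore fix
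$$\gamma_0\in(\gamma_-,\gamma_*)\ \text{ such that }\ \mathcal L=\mathcal L_{\gamma_0}\text{ is invertible}.$$
From now on $F=F^{\gamma_0}=c_0F_0+c_1F_1$, where $c_0,c_1>0$. The following stability property is proved in the appendix.

**(2.14)** *For all small $\delta>0$ the following holds. If $H$ is admissible and $|DH(P)-DF(P)|\le\delta^2|P|^{p-1}$ for all $P$, then there are $\gamma$ with $|\gamma-\gamma_0|\le\delta$ and a nonzero $\phi\in W^{1,p}(S;\mathbb R^N)$ such that $\mathcal A_H(\phi,\gamma)=0$.*

**The coefficient.** We claim that

**(2.15)** *$F$ is a uniform limit on $\{|P|=1\}$ of integrands $H_b$, where $b$ is a positive, $G$ invariant, periodic trigonometric polynomial.*

The lines $\mathbb Cv$ with $0\ne v\in\mathbb Z[i]^m$ are dense among all complex lines, and $G$ permutes them. So $c_0F_0$ is a uniform limit on $\{|P|=1\}$ of finite sums $\sum_jd_j|P\pi_j|^p$. Here the $\pi_j$ are the projections onto distinct lines $L_j$ of this kind, $d_j>0$, and the weighted family is $G$ invariant. Fix one such sum.

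The image $T_j$ of $L_j$ in $\mathbb T^n$ is a two dimensional torus. Near $T_j$, let $\nu_j(x)$ be the normal vector from the nearest point of $T_j$ to $x$, so that $\nabla\nu_j=I-\pi_j$. For small $\rho>0$, let $b_j$ be the multiple of $(\rho-|\nu_j|)_+$ with integral $d_j$, extended by zero. Then $b_j\le C\rho^{2-n}$, and $b_j$ is constant on each translate of $T_j$. The function
$$b=c_1+\sum_jb_j$$
is positive, continuous and $G$ invariant. For any periodic $v$, Jensen's inequality on $\mathbb T^n$ and on the translates of each $T_j$ gives
$$\int_{\mathbb T^n} b\,|P+\nabla v|^p\ge c_1|P|^p+\sum_j\int_{\mathbb T^n} b_j\,|(P+\nabla v)\pi_j|^p\ge c_1|P|^p+\sum_jd_j|P\pi_j|^p .\tag{2.16}$$

For the opposite inequality let $|P|=1$. Choose a smooth $f$ with $f=1$ on $[0,1]$ and $f=0$ on $[2,\infty)$, and take
$$v=-\sum_j f(|\nu_j|/\rho)\,P\nu_j .$$
Then $|\nabla v|\le C$ independently of $\rho$, and $v$ vanishes outside a set of measure $O(\rho^{n-2})$. On the support of $b_j$ we have $P+\nabla v=P\pi_j$, except at points within $2\rho$ of some $T_k$ with $k\ne j$. Since $L_j\cap L_k=\{0\}$, the set $T_j\cap T_k$ is finite, and the exceptional points lie within $C\rho$ of it. They have measure $O(\rho^n)$, so they contribute $O(\rho^2)$ to the energy. Hence
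$$H_b(P)\le c_1|P|^p+\sum_jd_j|P\pi_j|^p+C\rho^2 .\tag{2.17}$$
Finally, approximate $b$ uniformly by trigonometric polynomials and average them over $G$. As $b\ge c_1$, this changes $H_b$ by a factor arbitrarily close to $1$. Together with (2.16) and (2.17), this proves (2.15).

We can now finish the proof. Fix $\delta$ as in (2.14), so small that $[\gamma_0-\delta,\gamma_0+\delta]\subset(\gamma_-,\gamma_*)$. When $C^1$ convex functions converge locally uniformly to a $C^1$ function, so do their gradients. By (2.15) and homogeneity, we can therefore choose a positive trigonometric polynomial $b$ for which $H=H_b$ satisfies the hypotheses of (2.14).

We obtain $\phi\ne0$ and $\gamma\in(\gamma_-,\gamma_*)$ with $\mathcal A_{H_b}(\phi,\gamma)=0$. By (2.3) and strict convexity, $u=r^\gamma\phi$ is the unique minimizer of $\int_{B_1}H_b(\nabla v)\,dx$ with its boundary values. Let $u_\epsilon$ solve (1.1) with these boundary values. By minimality the $u_\epsilon$ are bounded in $W^{1,p}$, and by the homogenization theorem they converge weakly to $u$. The convergence is uniform because $p>n$.

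The gradient of $u$ is nonzero and homogeneous of degree $\gamma-1$. Thus $r^{-n}\int_{B_r}|\nabla u|^p=c\,r^{-p(1-\gamma)}$, and $\nabla u\notin L^q(B_r)$ for $q\ge n/(1-\gamma)$. Weak lower semicontinuity now gives (1.3). $\Box$

## 3. Appendix: Proof of (2.14)

In this section constants may depend on $F$, but not on $H$, $\delta$, or the integer $K$ below. For $K\ge2$, let $X^K$ be the space of equivariant maps whose components are restrictions to $S$ of polynomials of degree at most $K$. Put $X_0^K=X^K\cap X_0$. Since $Y\in X^K$, the spaces $X_0^K\times\mathbb R$ and $(X^K)^*$ have the same finite dimension. For $0\le t\le1$, define a continuous map between them by
$$\mathcal M_t(\psi,s)=\big[\,t\,\mathcal A_H(Y+\psi,\gamma_0+s)+(1-t)\,\mathcal L(\psi,s)\,\big]\Big|_{X^K}.\tag{3.1}$$

Suppose that $\|\psi\|_{L^2}+|s|\le\delta$. Write $\gamma=\gamma_0+s$, $P_0=P(Y,\gamma_0)$, and
$$Q=P(Y+\psi,\gamma)-P_0=\nabla_S\psi+(\gamma\psi+sY)\otimes\omega .$$
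Subtracting the equation $\mathcal A_F(Y,\gamma_0)=0$ gives
$$\begin{aligned}\langle\mathcal A_H(Y+\psi,\gamma),\xi\rangle={}&\int_S\big[DH(P_0+Q)-DF(P_0)\big]:(\nabla_S\xi-\kappa(\gamma)\,\xi\otimes\omega)\\&-(p-1)\,s\int_SDF(P_0):\xi\otimes\omega .\end{aligned}\tag{3.2}$$
Since $F-c_1F_1$ is convex, $|P_0|$ is a positive constant, and $p>3$, we have
$$\begin{gathered}\big[DF(P_0+Q)-DF(P_0)\big]:Q\ge c\,(|Q|^2+|Q|^p),\\ |DF(P_0+Q)-DF(P_0)|\le C\,(|Q|+|Q|^{p-1}),\\ |DF(P_0+Q)-DF(P_0)-D^2F(P_0)Q|\le C\,(|Q|^2+|Q|^p).\end{gathered}\tag{3.3}$$
By hypothesis, replacing $DH(P_0+Q)$ by $DF(P_0+Q)$ causes an error of at most $C\delta^2(1+|Q|^{p-1})$.

Take $\xi=\psi$ in (3.2). The matrix $\nabla_S\psi-\kappa\,\psi\otimes\omega$ differs from $Q$ by at most $C(|\psi|+|s|)$, and $|\nabla_S\psi|\le|Q|$. For small $\delta$, (3.3) and Young's inequality give
$$\langle\mathcal A_H(Y+\psi,\gamma),\psi\rangle\ge c\int_S(|Q|^2+|Q|^p)-C\int_S|\psi|^p-C\delta^2 .$$
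The middle term is absorbed by means of the inequality $\|\psi\|_{L^p}\le\tau\|\nabla_S\psi\|_{L^p}+C_\tau\|\psi\|_{L^2}$, which holds for every $\tau>0$. In the same way, (2.8) gives
$$\langle\mathcal L(\psi,s),\psi\rangle\ge c\int_S|Q|^2-C\delta^2 .$$
Hence
$$\mathcal M_t(\psi,s)=0\quad\text{implies}\quad\int_S|Q|^2+t\int_S|Q|^p\le C\delta^2 .\tag{3.4}$$
At such a zero, compare (3.2) with (2.8), using (3.4) and the last line of (3.3). For $\xi\in X^K$ this yields
$$|\langle\mathcal L(\psi,s),\xi\rangle|=t\,\big|\langle\mathcal A_H(Y+\psi,\gamma)-\mathcal L(\psi,s),\xi\rangle\big|\le C\delta^2\,\|\xi\|_{C^1}.\tag{3.5}$$

We assert that if $\delta$ is small and $K\ge1/\delta$, then no $\mathcal M_t$ has a zero with $\|\psi\|_{L^2}+|s|=\delta$. Otherwise there are such zeros $(\psi_k,s_k)$, for some $H_k$, $t_k$ and $K_k\ge1/\delta_k$, with $\delta_k\to0$. By (3.4), the pairs $\delta_k^{-1}(\psi_k,s_k)$ are bounded in $X_0\times\mathbb R$. A subsequence converges weakly there, and strongly in $L^2\times\mathbb R$, so its limit is nonzero. The union of the spaces $X^K$ is dense in $X$, and so (3.5) shows that the limit is in the kernel of $\mathcal L$. This contradicts the choice of $\gamma_0$.

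Fix such a $\delta$ and let $K\ge1/\delta$. The linear map $\mathcal M_0$ has no zero on the boundary of the ball $\|\psi\|_{L^2}+|s|<\delta$. It is thus invertible and has Brouwer degree $\pm1$ on that ball. By homotopy invariance, $\mathcal M_1$ has a zero $(\psi_K,s_K)$ in the ball.

It remains to let $K\to\infty$. Put $\phi_K=Y+\psi_K$, $\gamma_K=\gamma_0+s_K$, $P_K=P(\phi_K,\gamma_K)$ and $\Sigma_K=DH(P_K)$. By (3.4) with $t=1$, we may pass to a subsequence along which $\gamma_K\to\gamma$, $\phi_K\to\phi$ weakly in $W^{1,p}$ and strongly in $L^p$, and $\Sigma_K\to\Sigma$ weakly in $L^{p/(p-1)}$. Then $|\gamma-\gamma_0|\le\delta$, and $\phi\neq0$ because $\int_S\phi\cdot Y=\int_S|Y|^2$. By density,
$$\int_S\Sigma:(\nabla_S\xi-\kappa(\gamma)\,\xi\otimes\omega)=0\quad\text{for every equivariant }\xi\in W^{1,p}(S;\mathbb R^N).\tag{3.6}$$
Using $\phi_K$ in the equation $\mathcal M_1=0$, and $\phi$ in (3.6), we find
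$$\int_S\Sigma_K:P_K=(\gamma_K+\kappa(\gamma_K))\int_S\Sigma_K:\phi_K\otimes\omega\ \longrightarrow\ (\gamma+\kappa(\gamma))\int_S\Sigma:\phi\otimes\omega=\int_S\Sigma:P(\phi,\gamma).$$
Since $DH$ is monotone, it follows that
$$\int_S\big(\Sigma-DH(Z)\big):\big(P(\phi,\gamma)-Z\big)\ge0\qquad\text{for every matrix field } Z\in L^p(S).$$
Following Minty, take $Z=P(\phi,\gamma)\pm\tau Z'$ and let $\tau\downarrow0$. This gives $\Sigma=DH(P(\phi,\gamma))$. By (3.6) and averaging over $G$, we conclude that $\mathcal A_H(\phi,\gamma)=0$. This proves (2.14). $\Box$

*Remark. For the integrand $|P|^p$ all directions receive the same weight, which forces $\gamma\kappa=2n$ and hence $\gamma>1$. By (2.4), the complex line on which $|z|^{\gamma-2}z\otimes z$ has the most energy is the radial one. For large $p$ the integrand $F_0$ puts almost all of its weight on that line, and the relation becomes approximately $\gamma\kappa=4$. Since $\gamma\kappa=n-1$ at $\gamma=1$, this explains the restriction $n>5$.*
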